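\documentclass[10pt]{amsproc}

\title[Rigidity of the Morita equivalence]{Rigidity of the Morita equivalence between parametrized spectra and module spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Fpb}{\overline{\mathbf{F}}_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sp}{\mathcal{S}p}
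\newcommand{\Mod}{\mathcal{M}\mathrm{od}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\arr}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\cCAlg}{cCAlg}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}


\begin{abstract}
We prove that parametrized spectra over a space $B$ and modules over $\Sigma^\infty_+G$, for a topological monoid $G$, are equivalent as symmetric monoidal $\infty$-categories if and only if $G$ is group-like and $B\simeq BG$. There is no hypothesis on $B$ or $G$. This gives a converse to the Morita equivalence of Lind and Malkiewich, and we also compute the space of all such equivalences. Along the way we show that every simply connected space is determined by its $E_\infty$-coalgebra of integral chains, which removes the finite type hypothesis from the simply connected case of a theorem of Mandell.
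\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A parametrized spectrum over a connected space can be described by one fiber together with the action of the loop space on it. Lind and Malkiewich made this into a theorem about model categories \cite[Theorem 1.1]{LM}. For a well-based group-like topological monoid $G$, they showed that the category $\Sp_{BG}$ of May and Sigurdsson \cite{MS} is Quillen equivalent to the category of $\Sigma^\infty_+G$-modules. Their equivalence carries the fiberwise smash product to the smash product with the diagonal action \cite[Theorem 1.2]{LM}. The underlying statement about $\infty$-categories is due to Ando, Blumberg and Gepner \cite{ABG}, and further models are compared in \cite[\S8.1]{Malk}, \cite[\S2.2]{BM} and \cite{HSS}.

These results pass from an identification $B\simeq BG$ to an equivalence of categories. One may ask whether such an equivalence can arise in any other way. It can if smash products are ignored (Example \ref{ex:james}). We prove that it cannot if they are respected, so that the Morita equivalence characterizes the classifying space.

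\begin{theorem}\label{thm:main}
Let $G$ be any topological monoid and let $B$ be any space. The following are equivalent.
\begin{itemize}
\item[(i)] $G$ is group-like and $B$ is weakly equivalent to $BG$.
\item[(ii)] There is a symmetric monoidal equivalence $\Sp_B\simeq\Mod_{\Sigma^\infty_+G}$.
\item[(iii)] There is a $\bZ$-linear symmetric monoidal equivalence between $H\bZ$-modules parametrized over $B$ and modules over $H\bZ\wedge G_+$.
\end{itemize}
The same holds for a small topological category $\cC$ in place of $G$, with diagrams in place of modules, when ``group-like'' is read as ``$\pi_0\cC$ is a groupoid''. In particular, two spaces are weakly equivalent if and only if their symmetric monoidal $\infty$-categories of parametrized spectra are equivalent.
\end{theorem}

The equivalences in the theorem are equivalences of $\infty$-categories. As observed in the introduction of \cite{LM}, an equivalence as in (ii) is always induced by a zig-zag of Quillen equivalences. The implication (i)$\Rightarrow$(ii) is the known Morita equivalence, and our contribution is the converse.

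One might expect a stronger statement, that every symmetric monoidal equivalence is pullback along a map of spaces. This is false (Example \ref{ex:exotic}), and we determine exactly how it fails. For a simply connected space $X$, write $X^\wedge=\prod_pX^\wedge_p$ for the product of its $p$-completions and $\cL X^\wedge$ for the free loop space of $X^\wedge$. Put
\[
\Lambda X=X\times_{X^\wedge}\cL X^\wedge .
\]
An arbitrary space $B$ maps to its fundamental groupoid $\Pi B$ with simply connected fibers $B_b$, and we put $\Lambda B=\colim_{b\in\Pi B}\Lambda B_b$. There is a projection $\rho\colon\Lambda B\to B$, with a section given by the constant loops.

Let $R$ be the sphere spectrum $\bS$ or the integers $\bZ$, and let $\Mod_R^B$ denote the $R$-modules parametrized over $B$. By a \emph{tensor functor} we mean an $R$-linear symmetric monoidal functor that preserves limits and colimits. Pullback functors and $R$-linear symmetric monoidal equivalences are examples.

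\begin{theorem}\label{thm:classification}
For all spaces $A$ and $B$, the $\infty$-category of tensor functors $\Mod_R^B\to\Mod_R^A$ is an $\infty$-groupoid, equivalent to $\Map(A,\Lambda B)$. The functor $f^*$ corresponds to $f\colon A\to B$ followed by the section. The functor corresponding to $g\colon A\to\Lambda B$ is an equivalence if and only if $\rho g\colon A\to B$ is a weak equivalence.
\end{theorem}

The main step is a computation with the $E_\infty$-coalgebra $R[X]=R\wedge X_+$.

\begin{theorem}\label{thm:coalgebra}
For every simply connected space $X$ and every space $A$, there is a natural equivalence
\[
\Map_{\cCAlg_R}(R[A],R[X])\simeq\Map(A,\Lambda X).
\]
Two simply connected spaces are weakly equivalent if and only if their $E_\infty$-coalgebras of integral chains are equivalent.
\end{theorem}

The closest earlier result is due to Mandell \cite{Man}. He proved that a nilpotent space \emph{of finite type} is determined by its $E_\infty$-algebra of integral cochains, and the space $X\times_{X^\wedge}\cL X^\wedge$ appears in his Theorem B. He suggested that coalgebras should allow one to drop the finite type hypothesis. This was carried out at a single prime by Bachmann and Burklund \cite{BB}, and their theorem was lifted to Witt vector coefficients by Riedel \cite{Rie}. We use both of their results. For arbitrary fundamental groups, Rivera, Wierstra and Zeinalian \cite{RWZ} showed that a more rigid invariant, the simplicial coalgebra of chains up to cobar quasi-isomorphism, determines a space one field at a time, and integrally when the universal cover has finite type. See \cite{Ste} for recent work on simplicial coalgebras, and \cite{Yuan} for a model of finite simply connected spaces by spherical cochains with extra Frobenius data.

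Our proof of Theorem \ref{thm:coalgebra} follows Mandell's plan of using the arithmetic square and the Witt vectors of $\Fpb$. Two further ingredients are needed. Without finite type, completion is not a change of coefficient ring, so we allow the coefficients to be a lax monoidal functor. We also need the rational and $p$-adic descriptions to be glued coherently in $X$, because the fundamental group acts on the universal cover. A solution of the equation $\phi(t)=t+1$ in the Witt vectors provides this gluing.

\subsection*{Outline}
In \S\ref{sec:points}, we define the space of points of a coalgebra and prove its exactness properties. In \S\ref{sec:local}, we compute it with rational and with $p$-adic coefficients. In \S\ref{sec:glue}, we glue these computations and obtain Theorem \ref{thm:coalgebra}. In \S\ref{sec:fiber}, we identify the space of fiber functors on $\Mod_R^B$ with $\Lambda B$; this is where the fundamental group enters. In \S\ref{sec:morita}, we deduce Theorems \ref{thm:main} and \ref{thm:classification} and give examples showing that they are sharp.

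\subsection*{Conventions}
We work with $\infty$-categories, so all limits, colimits and tensor products are derived. We write $\cS$ for spaces, and identify a space with its opposite. By definition $\Mod_R^B=\Fun(B,\Mod_R)$ with the pointwise tensor product. For $R=\bS$ this is the $\infty$-category underlying the May--Sigurdsson model category \cite{ABG,HSS}. Likewise $\cC$-diagrams of spectra form $\Fun(\cC,\Sp)$ with the pointwise smash product, and $\Sigma^\infty_+G$-modules are the case of one object. The classifying space $B\cC$ is the homotopy invariant one, so for a monoid that is not well-based it is the fat realization of the nerve. All algebras and coalgebras are $E_\infty$ unless stated otherwise. Simply connected spaces are connected.

\section{Coalgebras and their points}\label{sec:points}

In this section $R$ may be any connective $E_\infty$-ring. In the category $\cCAlg_R$ of coalgebras, colimits are computed on underlying modules, the product is the tensor product, and $R$ is terminal. A \emph{point} of a coalgebra $C$ is a coalgebra map $R\to C$. The space of points $\Pt(C)$ defines a right adjoint to $R[-]\colon\cS\to\cCAlg_R$.

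We need points with more general coefficients. As in \cite{BB}, it is convenient to pass to pro-objects. Working in a larger universe, let $\cE=\Ind(\Mod_R^\op)$ and let $h\colon\Mod_R^\op\to\cE$ be the Yoneda embedding. The tensor product extends to $\cE$ so as to preserve colimits in each variable, and $h$ is exact and symmetric monoidal \cite[\S4.8.1]{HA}. The objects of $\cE$ are the exact functors $\Theta\colon\Mod_R\to\Sp$, with $\Map_\cE(hN,\Theta)=\Omega^\infty\Theta(N)$. The product is Day convolution, so an algebra structure on $\Theta$ is a lax symmetric monoidal structure \cite{Gla}.

\begin{definition}
A \emph{coefficient functor} is an exact lax symmetric monoidal functor $\Theta\colon\Mod_R\to\Sp$. It is \emph{connective} if it preserves connective objects, and \emph{rational} if its values are rational. For a coalgebra $C$ we put
\[
\Pt_\Theta(C)=\Map_{\CAlg(\cE)}(hC,\Theta).
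\]
We abbreviate $\Pt_\Theta(R[X])$ to $\Pt_\Theta(X)$.
\end{definition}

An $R$-algebra $R'$ gives a coefficient functor $\Theta_{R'}=-\otimes_RR'$, and we write $\Pt_{R'}$ for its points. By the base change adjunction, $\Pt_{R'}(C)$ is the space of points of the $R'$-coalgebra $C\otimes_RR'$. In particular $\Pt_R=\Pt$. Since $\Theta_R$ is the unit of $\cE$, there are natural maps
\[
\can\colon\Pt(C)\arr\Pt_\Theta(C),\qquad \eta\colon X\arr\Pt_\Theta(X).
\]
The space $\Pt_\Theta(C)$ preserves finite products in $C$. It preserves all limits in $\Theta$, and these are computed objectwise.

\begin{lemma}\label{lem:powers}
\leavevmode
\begin{itemize}
\item[(i)] Let $C\to C_\alpha$ be a cone of coalgebras such that $\Theta(C^{\otimes n})\simeq\lim_\alpha\Theta(C_\alpha^{\otimes n})$ for all $n\ge0$. Then $\Pt_\Theta(C)\simeq\lim_\alpha\Pt_\Theta(C_\alpha)$.
\item[(ii)] If $\Theta\to\Theta'$ is an equivalence on every $C^{\otimes n}$, then $\Pt_\Theta(C)\simeq\Pt_{\Theta'}(C)$.
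\end{itemize}
\end{lemma}

\begin{proof}
Let $\bP$ be the free algebra monad on $\cE$. The bar resolution of $hC$ gives
\[
\Pt_\Theta(C)\simeq\Tot\Map_\cE(\bP^{\bullet}hC,\Theta).
\]
The iterate $\bP^shC$ is a sum of objects $(hC^{\otimes n})_{h\Gamma}$ with $\Gamma$ finite, indexed independently of $C$. So each term of the cosimplicial space is a product of spaces $\Omega^\infty\Theta(C^{\otimes n})^{h\Gamma}$, naturally in $C$ and $\Theta$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:EM}
Let $\Theta$ be connective and let $(X,x)$ be a simply connected pointed space.
\begin{itemize}
\item[(i)] If $T\colon X\to\cCAlg_R$ has connective values, then
\[
\Pt_\Theta(T(x))\arr\Pt_\Theta(\colim_XT)\arr\Pt_\Theta(X)
\]
is a fiber sequence over $\eta(x)$. In particular, $\Pt_\Theta$ preserves fiber sequences of spaces with base $X$.
\item[(ii)] $\Pt_\Theta(X)\simeq\lim_m\Pt_\Theta(P_mX)$, where $P_mX$ is the Postnikov tower.
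\end{itemize}
\end{lemma}

\begin{proof}
Put $C=\colim_XT$. Consider the cosimplicial space $X\times X^\bullet$ that computes the pullback $X\times_X\{x\}$. It lies over $X$ through its first coordinate. Taking the colimit of $T$ over each of its terms gives a coaugmented cosimplicial coalgebra
\[
T(x)\arr C\otimes R[X]^{\otimes\bullet},
\]
which is the cobar construction of $C\to R[X]\leftarrow R$.

We claim that the fiber of $T(x)\to\Tot_s$ is $s$-connective. This fiber is a colimit-preserving functor of the local system of modules underlying $T$. Connective local systems are generated under colimits by $x_!R$, so it is enough to treat that one. We then have the cobar construction of the path fibration. The fiber of $\Tot_s\to\Tot_{s-1}$ is $\Sigma^{-s}\widetilde R[X]^{\otimes s}$, where the tilde denotes reduced chains, and this is $s$-connective. The totalization is $R[\Omega X]$. For $R=\bZ$ this is the Eilenberg--Moore theorem \cite{Dwy}, and the connectivity estimate lets us deduce it for $\bS$ and then for $R$. The claim follows.

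The $n$th tensor power of our cosimplicial object is the same construction for the external power of $T$ on $X^n$, so it satisfies the same estimate. Since $\Theta$ is exact and connective, Lemma \ref{lem:powers}(i) applies. It gives
\[
\Pt_\Theta(T(x))\simeq\Tot\bigl(\Pt_\Theta(C)\times\Pt_\Theta(X)^\bullet\bigr),
\]
which is the required fiber. For a fibration over $X$, take $T$ to be the chains on the fibers. Part (ii) follows from the same lemma, because $R[X^n]\to R[(P_mX)^n]$ has $m$-connective fiber.
\end{proof}

\begin{lemma}\label{lem:sums}
If $\pi_0R$ is an integral domain, then $\Pt(\bigoplus_iC_i)\simeq\coprod_i\Pt(C_i)$.
\end{lemma}

\begin{proof}
Put $C=\bigoplus_iC_i$. The algebra $hC$ is the product of $hC_i$ and $h(\bigoplus_{j\ne i}C_j)$, so $hC_i$ is its localization at an idempotent $e_i$. Hence $\Pt(C_i)$ is the union of the components of $\Pt(C)$ on which $e_i$ takes the value $1$. A point of $C$ has an underlying element $(c_i)\in\bigoplus_i\pi_0C_i$, and the value of $e_i$ is the counit applied to $c_i$. These values are orthogonal idempotents of $\pi_0R$, almost all zero, with sum $1$. Exactly one of them is $1$.
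\end{proof}

\section{Rational and $p$-adic points}\label{sec:local}

In this section we compute the points of a simply connected space $X$ locally. The ground ring is $\bZ$, except in Lemma \ref{lem:lift}(ii). For a module $N$ let $N^\wedge=\prod_p\lim_jN/p^j$. Let $W(\Fpb)$ be the ring of Witt vectors and let $\bW=\prod_pW(\Fpb)$. We use the coefficient functors
\[
\Theta^\wedge(N)=N^\wedge,\qquad
\Theta^\wedge_\bQ(N)=N^\wedge\otimes\bQ,\qquad
\Theta^\wedge_\bW(N)=(N\otimes\bW)^\wedge .
\]
They are connective, since the maps $\pi_0N/p^{j+1}\to\pi_0N/p^j$ are surjective.

We recall the standard properties of completion \cite{BK,DDK}, none of which needs finite type. The space $X^\wedge$ is simply connected, and its homotopy groups $M$ satisfy $M\simeq M^\wedge$. The map $X\to X^\wedge$ is a mod $p$ homology equivalence for every $p$. Finally, there is an arithmetic square
\begin{equation}\label{eq:arith}
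X\simeq X^\wedge\times_{(X^\wedge)_\bQ}X_\bQ .
\end{equation}

\begin{lemma}\label{lem:stable}
Let $\Theta$ be connective and rational, and let $X$ be pointed and $(m-1)$-connected with $m\ge2$. The map $\Pt_\Theta(X)\to\Omega^\infty\Theta(\widetilde\bZ[X])$ that takes a point to its underlying element is an isomorphism on $\pi_i$ for $i\le2m-2$. In particular, $\Pt_\Theta(X)$ is simply connected.
\end{lemma}

\begin{proof}
Put $N=\widetilde\bZ[X]$. The basepoint augments $h\bZ[X]$, which is therefore obtained by adjoining a unit to a nonunital algebra $hN$ \cite[\S5.4.4]{HA}. Let $\bP_+$ be the free nonunital algebra monad. Then $\Pt_\Theta(X)$ is the totalization of the cosimplicial space $\Map_\cE(\bP_+^\bullet hN,\Theta)$, which is pointed by the zero maps. The map in the statement is the projection to $\Tot_0$.

The summands of $\bP_+^shN$ are indexed by chains of $s$ surjections from a set of $n\geq1$ elements to a point. The degenerate summands are those in which some surjection is a bijection. The $s$th normalized term is therefore a product of spaces $\Omega^\infty\Theta(N^{\otimes n})^{h\Gamma}$ with $n\ge s+1$ and $\Gamma$ finite. Homotopy fixed points of a finite group do not lower the connectivity of a rational spectrum, so this term is $m(s+1)$-connective.

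It follows that the fiber of $\Tot_s\to\Tot_{s-1}$ over the basepoint is $(m(s+1)-s)$-connective. This number is at least $2m-1$ for $s\ge1$, and tends to infinity. Since $\Tot_0$ is connected, so is each $\Tot_s$, and the lemma follows.
\end{proof}

Part (i) of the next proposition is a form of Quillen's coalgebra model \cite{Qui}. We include it because the same argument proves part (ii).

\begin{proposition}\label{prop:rational}
Let $X$ be simply connected.
\begin{itemize}
\item[(i)] The map $\eta\colon X\to\Pt_\bQ(X)$ is a rationalization.
\item[(ii)] For $Y=X^\wedge$, the map $\Pt_\bQ(Y)\to\Pt_{\Theta^\wedge_\bQ}(Y)$ is an equivalence.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Theta$ be connective and rational, and let $M$ be an abelian group. For $m<r<2m$ we have $H_r(K(M,m))\cong\pi_{r-m}(H\bZ\wedge HM)$. This group has finite exponent, because the positive homotopy groups of $H\bZ\wedge H\bZ$ are finite. The functor $\Theta$ kills groups of finite exponent, so $\Theta(\widetilde\bZ[K(M,m)])\to\Theta(M[m])$ is an isomorphism on $\pi_r$ for $r<2m$. For $n\ge2$ and $j$ large, Lemmas \ref{lem:EM} and \ref{lem:stable} now give
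\[
\pi_i\Pt_\Theta(K(M,n))\cong\pi_{i+j}\Pt_\Theta(K(M,n+j))\cong\pi_i\Theta(M[n]).
\]
This is natural in $\Theta$, and on $\pi_n$ the map $\eta$ becomes the unit map $M\to\pi_0\Theta(M)$.

This proves (i) for $K(M,n)$. It also proves the conclusion of (ii) for $K(M,n)$ when $M\simeq M^\wedge$. Now use the fiber sequences $P_nX\to P_{n-1}X\to K(\pi_nX,n+1)$, and those for $Y$. Lemma \ref{lem:EM}(i) and the five lemma prove both statements for each Postnikov stage, and Lemma \ref{lem:EM}(ii) passes to the limit.
\end{proof}

The $p$-adic input consists of two known theorems, which we state in the form we use.

\begin{theorem}\label{thm:cited}
\leavevmode
\begin{itemize}
\item[(i)] \textup{(Bachmann--Burklund \cite[Theorem 1.2]{BB}.)} The functor $\Fpb[-]$ from nilpotent $p$-complete spaces to $\Fpb$-coalgebras is fully faithful. Hence $\eta\colon X\to\Pt_{\Fpb}(X)$ is a $p$-completion for simply connected $X$.
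\item[(ii)] \textup{(Riedel \cite[Theorem C]{Rie}.)} If $k$ is a field of characteristic $p$ and $X$ is connected, then $k[X]$ is formally \'etale. Hence $\Pt_k(X)\to\Pt_{k\oplus k[m]}(X)$ is an equivalence for $m\ge0$, where $k\oplus k[m]$ is the trivial square-zero extension.
\end{itemize}
\end{theorem}

The next lemma is the usual consequence of being formally \'etale; compare \cite[\S3]{Man} and \cite[Theorem A]{Rie}.

\begin{lemma}\label{lem:lift}
\leavevmode
\begin{itemize}
\item[(i)] If $X$ is simply connected and $Y=X^\wedge$, then $\eta\colon Y\to\Pt_{\Theta^\wedge_\bW}(Y)$ is an equivalence.
\item[(ii)] Let $C$ be a connective $\bS$-coalgebra such that $C\otimes\bZ\simeq\bZ[Z]$ as coalgebras, for some space $Z$. Then $\Pt(C)\to\Pt_\bZ(C)$ is an equivalence.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sums}, applied over $k$ and over $k\oplus k[m]$ with $m\geq 1$, the equivalence of Theorem \ref{thm:cited}(ii) holds for disconnected spaces too. It follows that $\Pt_{R'}\to\Pt_{R''}$ is an equivalence on our coalgebras whenever $R'\to R''$ is a pullback of some $k\to k\oplus k[m]$ with $m\geq 1$.

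For (i), each map $W(\Fpb)/p^{j+1}\to W(\Fpb)/p^j$ is such a pullback, with $k=\Fpb$ and $m=1$. Since $\Theta^\wedge_\bW=\prod_p\lim_j\Theta_{W(\Fpb)/p^j}$, we obtain
\[
\Pt_{\Theta^\wedge_\bW}(Y)\simeq\prod_p\Pt_{\Fpb}(Y)\simeq\prod_pY^\wedge_p\simeq Y.
\]

For (ii), the map $\tau_{\le n}\bS\to\tau_{\le n-1}\bS$ is a square-zero extension by the finite group $\pi_n\bS$ in degree $n\geq 1$ \cite[\S7.4.1]{HA}. A composition series for that group factors the map into pullbacks of maps $\bF_p\to\bF_p\oplus\bF_p[n+1]$. So $\Pt_{\tau_{\le n}\bS}(C)\simeq\Pt_\bZ(C)$ for all $n$. The map $\Theta_\bS\to\lim_n\Theta_{\tau_{\le n}\bS}$ is an equivalence on connective spectra, and Lemma \ref{lem:powers}(ii) finishes the proof.
\end{proof}

\section{The points of a simply connected space}\label{sec:glue}

In this section we prove the following more precise form of Theorem \ref{thm:coalgebra}. From now on $R$ is $\bS$ or $\bZ$.

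\begin{theorem}\label{thm:points}
For simply connected $X$ there is a natural equivalence $\Pt(X)\simeq\Lambda X$. In particular, $\Pt(X)$ is connected. The resulting projection $\rho\colon\Pt(X)\to X$ satisfies $\rho\eta\simeq\id$, and for $k=\bQ$ or $\Fpb$ there is a natural homotopy
\begin{equation}\label{eq:compat}
\eta\circ\rho\simeq\can\colon\Pt(X)\arr\Pt_k(X).
\end{equation}
\end{theorem}

By Lemma \ref{lem:lift}(ii) we may take $R=\bZ$. We first express the unit $\Theta_\bZ$ as the homotopy fixed points of an automorphism.

Let $\phi$ be the automorphism of $\bW$ given by Frobenius on each factor. The sequence
\[
0\arr\prod_p\bZ_p\arr\bW\xrightarrow{\ \phi-1\ }\bW\arr0
\]
is exact, because it is so modulo each $p$ by Artin--Schreier theory. Choose an element of $\bW$ on which $\phi-1$ takes the value $1$. It defines a ring map $\bQ[t]\to\bW\otimes\bQ$, which is equivariant if we set $\phi(t)=t+1$. Define a coefficient functor with an automorphism $\phi$ by
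\[
\Xi(N)=(N\otimes\bW)^\wedge\times_{(N\otimes\bW)^\wedge\otimes\bQ}(N\otimes\bQ[t]).
\]
We write $(-)^{h\phi}$ for homotopy fixed points of the action of the infinite cyclic group generated by $\phi$. On spectra this is the fiber of $\phi-1$.

The exact sequence gives $(\Theta^\wedge_\bW)^{h\phi}\simeq\Theta^\wedge$. The difference operator $\phi-1$ on $\bQ[t]$ is surjective with kernel $\bQ$. Hence
\begin{equation}\label{eq:fracture}
\Xi^{h\phi}\simeq\Theta^\wedge\times_{\Theta^\wedge_\bQ}\Theta_\bQ\simeq\Theta_\bZ,
\end{equation}
where the second equivalence is the arithmetic square for modules. If we forget $\phi$, there are also maps of coefficient functors
\begin{equation}\label{eq:special}
\Xi\arr\Theta_\bQ,\qquad\Xi\arr\Theta_{\Fpb}.
\end{equation}
The first sets $t=0$ and the second reduces modulo $p$.

\begin{lemma}\label{lem:complete}
For $Y=X^\wedge$ there is a natural equivalence $j\colon\cL Y\to\Pt(Y)$. For $k=\bQ$ or $\Fpb$, there is a natural homotopy $\can\circ j\simeq\eta\circ\ev$ of maps $\cL Y\to\Pt_k(Y)$.
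\end{lemma}

\begin{proof}
The map $\eta\colon Y\to\Pt_\Xi(Y)$ is equivariant for the trivial action on $Y$. Taking homotopy fixed points and using \eqref{eq:fracture}, we define
\[
j\colon\cL Y=Y^{h\phi}\arr\Pt_\Xi(Y)^{h\phi}\simeq\Pt(Y).
\]
By Lemma \ref{lem:lift}(i), its composite with
\[
\Pt(Y)\arr\Pt_{\Theta^\wedge}(Y)\simeq\Pt_{\Theta^\wedge_\bW}(Y)^{h\phi}
\]
is an equivalence. By \eqref{eq:fracture}, the last displayed map is a pullback of $\Pt_\bQ(Y)\to\Pt_{\Theta^\wedge_\bQ}(Y)$, so it is an equivalence by Proposition \ref{prop:rational}(ii). Therefore $j$ is an equivalence.

The forgetful map from homotopy fixed points is $\ev$ for $Y$, and is $\can\colon\Pt(Y)\to\Pt_\Xi(Y)$ for $\Pt_\Xi(Y)$. Its naturality gives $\can\circ j\simeq\eta\circ\ev$ as maps to $\Pt_\Xi(Y)$. Now compose with \eqref{eq:special}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Put $Y=X^\wedge$. Each map $\bZ[X^n]\to\bZ[Y^n]$ is an equivalence after completion. By Lemma \ref{lem:powers}(i), $X$ and $Y$ have the same points with coefficients in $\Theta^\wedge$, $\Theta^\wedge_\bQ$ and $\Theta_{\Fpb}$. Comparing the pullbacks \eqref{eq:fracture} for $X$ and $Y$ gives the first equivalence in
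\[
\Pt(X)\simeq\Pt(Y)\times_{\Pt_\bQ(Y)}\Pt_\bQ(X)\simeq\cL Y\times_{Y_\bQ}X_\bQ\simeq\cL Y\times_YX=\Lambda X.
\]
The second is Proposition \ref{prop:rational}(i) together with Lemma \ref{lem:complete}, which also shows that the map $\cL Y\to Y_\bQ$ is evaluation followed by rationalization. The third is \eqref{eq:arith}.

The homotopy \eqref{eq:compat} for $k=\bQ$ is part of this description. For $k=\Fpb$ it follows from Lemma \ref{lem:complete}, since $\Pt_k(X)\simeq\Pt_k(Y)$. The space $\Lambda X$ is connected because $Y$ is simply connected.

Finally, the inclusion of simply connected spaces into $\cS$ is corepresented by the point, and $\Lambda(*)\simeq*$. By the Yoneda lemma there is an essentially unique natural map $X\to\Lambda X$. So $\eta$ is the section by constant loops, and $\rho\eta\simeq\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coalgebra}]
The first statement follows from the adjunction between $R[-]$ and $\Pt$. Suppose that $A$ is simply connected and that $v\colon\bZ[A]\to\bZ[X]$ is an equivalence of coalgebras. Let $f\colon A\to\Pt(X)\to X$ be its adjoint followed by $\rho$. By \eqref{eq:compat} we have $k[f]\simeq v\otimes k$ for $k=\bQ$ and for every $k=\Fpb$. Thus $f$ is an integral homology equivalence of simply connected spaces.
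\end{proof}

\section{Fiber functors}\label{sec:fiber}

A \emph{fiber functor} on $\Mod_R^B$ is a tensor functor to $\Mod_R$. In this section we compute the $\infty$-category $\Fib(B)$ of fiber functors and monoidal transformations. It is covariant in $B$, and it receives a natural map from $B$, given by $x\mapsto x^*$.

\begin{theorem}\label{thm:fiber}
For every space $B$ there is an equivalence $\Fib(B)\simeq\Lambda B$, under which $x\mapsto x^*$ is the section by constant loops.
\end{theorem}

We first reduce to connected spaces. The unit of $\Mod_R^B$ is a sum of objects $1_i$ supported on the components $B_i$. As $R$ is indecomposable, a fiber functor is nonzero on exactly one $1_i$, and so it factors through $\Mod_R^{B_i}$. There is no monoidal transformation between fiber functors belonging to different components, since it would give a coalgebra map $R\to0$. Hence $\Fib(B)=\coprod_i\Fib(B_i)$.

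For the rest of the section let $(B,x)$ be connected and pointed. Write $G=\Omega B$ and $\pi=\pi_1B$. Let $\widetilde B$ be the universal cover, and let $G_0=\Omega\widetilde B$.

We describe fiber functors by local systems of coalgebras, which play the role of torsors. The same description appears in \cite[\S2.1]{Kei}. Since $\Mod_R^B\simeq\cS_{/B}\otimes\Mod_R$, a fiber functor $\omega$ is determined by its restriction to the cartesian monoidal category $\cS_{/B}$. Symmetric monoidal functors $\cS_{/B}\to\Mod_R$ are the same as finite-product-preserving functors $\cS_{/B}\to\cCAlg_R$, by the dual of \cite[Theorem 2.4.3.18]{HA}. A colimit-preserving functor on $\cS_{/B}$ is determined by its restriction to $B$. We therefore have a fully faithful functor
\[
\Fib(B)\arr\Fun(B,\cCAlg_R),\qquad\omega\longmapsto T,\qquad T(y)=\omega(y_!R),
\]
and we identify $\omega$ with $T$. Such a $T$ has the following properties.
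\begin{itemize}
\item[(a)] $\colim_BT\simeq R$. This says that $\omega$ preserves the unit.
\item[(b)] The map $T(x)\otimes R[G]\to T(x)\otimes T(x)$, given by comultiplication followed by the action on the second factor, is an equivalence. Indeed, the product of $x$ with itself in $\cS_{/B}$ is $G\times x$.
\item[(c)] $T(x)$ is a perfect $R[G]$-module. Indeed, $\omega(M)\simeq T(x)\otimes_{R[G]}M(x)$, and such a functor preserves limits exactly when $T(x)$ is perfect.
\end{itemize}
The fiber functor $x^*$ corresponds to the left Kan extension $T^x$ of the terminal coalgebra along $x$. Thus
\begin{equation}\label{eq:yoneda}
T^x(x)=R[G],\qquad\Map(T^x,T)\simeq\Pt(T(x)).
\end{equation}

\begin{lemma}\label{lem:field}
Let $T\in\Fib(B)$, let $k$ be an algebraically closed field, and put $H=\pi_*(T(x)\otimes_Rk)$.
\begin{itemize}
\item[(i)] The graded coalgebra $H$ has a group-like element $e$. For every such $e$, the map $H_*(G;k)\to H$, $g\mapsto eg$, is an isomorphism.
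\item[(ii)] $T(x)$ is connective.
\item[(iii)] Every morphism in $\Fib(B)$ is an equivalence.
\end{itemize}
\end{lemma}

\begin{proof}
By (a), $H$ is nonzero. So it has a nonzero finite-dimensional graded subcoalgebra. The dual is a finite-dimensional graded-commutative algebra, in which the elements of nonzero degree generate a nilpotent ideal. This algebra therefore has a graded homomorphism to $k$, which is a group-like element $e\in H_0$.

By (b), the map $H\otimes H_*(G;k)\to H\otimes H$, $a\otimes g\mapsto\sum a'\otimes a''g$, is an isomorphism of left $H$-comodules. In a cofree comodule $H\otimes V$, the elements $m$ with coaction $e\otimes m$ form the subspace $e\otimes V$. Restricting the isomorphism to these subspaces proves (i).

By (c), $T(x)$ is bounded below, and its lowest nonzero homotopy group $M=\pi_jT(x)$ is finitely generated over $\bZ[\pi]$. If $j<0$, then (i) gives $M\otimes k=H_j=0$ for every $k$, so $M$ is torsion and divisible. Being torsion and finitely generated over $\bZ[\pi]$, it has finite exponent. Thus $M=0$, a contradiction. This proves (ii).

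A morphism $T\to T'$ induces an $H_*(G;k)$-linear map on homology that carries group-like elements to group-like elements. By (i) it is an isomorphism for every $k$. By (ii) the morphism is an equivalence.
\end{proof}

The next lemma is where we use arithmetic. For finite $\pi$ it is the familiar consequence of Minkowski's theorem that $\bZ$ has no nontrivial connected Galois extensions; compare \cite{Rog}.

\begin{lemma}\label{lem:minkowski}
If $R=\bZ$ and $B=K(\pi,1)$, then $T(x)$ has a point for every $T\in\Fib(B)$.
\end{lemma}

\begin{proof}
Write $P=T(x)$. By Lemma \ref{lem:field}, $P$ is connective, and $P\otimes k\simeq k[\pi]$ as a $k[\pi]$-module and as a coalgebra, for each algebraically closed $k$.

We first show that $P\otimes_{\bZ[\pi]}N$ is discrete for every discrete module $N$. If $N$ is a module over $\bQ[\pi]$ or $\bF_p[\pi]$, this can be checked after extending scalars to $k$, where it is clear. It follows for torsion modules by extensions and filtered colimits. If $N$ is torsion-free, then $P\otimes_{\bZ[\pi]}N$ is connective, and it is the fiber of a map of discrete objects because of the sequence $N\to N_\bQ\to N_\bQ/N$. So it is discrete. A general $N$ is an extension of a torsion-free module by a torsion module.

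Thus $P$ is a discrete flat $\bZ[\pi]$-module. By (c) it is finitely presented, hence projective. In particular it is a free abelian group. Its coalgebra structure is then an ordinary cocommutative one, and a point is the same as a group-like element.

Choose a nonzero finite-dimensional subcoalgebra $V\subset P\otimes\bQ$, and put $P_0=P\cap V$. This is a free abelian group of finite rank $n\geq 1$ with $P/P_0$ torsion-free. Hence $P_0$ is a subcoalgebra, and $P_0\otimes k$ embeds in $P\otimes k\cong k[\pi]$. Every subcoalgebra of $k[\pi]$ is spanned by elements of $\pi$. So the dual ring $P_0^\vee$ satisfies $P_0^\vee\otimes k\cong k^n$ for every $k$, which means that it is finite \'etale over $\bZ$. By Minkowski's theorem $P_0^\vee\cong\bZ^n$. Any of the projections to $\bZ$ is a group-like element of $P$.
\end{proof}

\begin{proposition}\label{prop:connected}
The $\infty$-category $\Fib(B)$ is a connected $\infty$-groupoid, and its loop space at $x^*$ is $\Pt(G)$.
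\end{proposition}

\begin{proof}
By Lemma \ref{lem:field}(iii) and \eqref{eq:yoneda}, it is enough to show that $T(x)$ always has a point.

Suppose first that $R=\bZ$, and let $q\colon B\to K(\pi,1)$ be the canonical map. The fiber functor $\omega q^*$ corresponds to a local system whose value at the basepoint is $\colim_{\widetilde B}T$. By Lemma \ref{lem:minkowski} this coalgebra has a point. Since $T$ is connective, Lemma \ref{lem:EM} gives a fiber sequence
\[
\Pt(T(x))\arr\Pt(\colim_{\widetilde B}T)\arr\Pt(\widetilde B).
\]
The total space is nonempty, and the base is connected by Theorem \ref{thm:points}. So the fiber is nonempty.

Now let $R=\bS$. The base change of $\omega$ to $\bZ$ is a fiber functor, because $T(x)\otimes\bZ$ is perfect over $\bZ[G]$. By the first case $T(x)\otimes\bZ\simeq\bZ[G]$ as coalgebras. Lemma \ref{lem:lift}(ii) lifts a point of this coalgebra to $T(x)$.
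\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
Suppose first that $B$ is simply connected. For $T\in\Fib(B)$, property (a) gives a point
\[
c(T)\colon R\simeq\colim_BT\arr\colim_BR=R[B].
\]
This defines a map $c\colon\Fib(B)\to\Pt(B)$, natural in $B$. Since $\Pt(\colim_BT)$ is contractible, Lemma \ref{lem:EM} identifies $\Pt(T(x))$ with the space of paths from $\eta(x)$ to $c(T)$, naturally in $T$. So the fiber of $c$ over $\eta(x)$ is the space of pairs consisting of $T$ and a point of $T(x)$. By \eqref{eq:yoneda} this is the undercategory of $T^x$ in the $\infty$-groupoid $\Fib(B)$, which is contractible. As $\Pt(B)$ is connected, $c$ is an equivalence. Theorem \ref{thm:points} now gives a natural equivalence $\Fib(B)\simeq\Lambda B$. It carries $x\mapsto x^*$ to the section, by the uniqueness noted in the proof of that theorem.

For a general connected $B$, naturality gives a map of connected spaces under $B$,
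\[
\Lambda B\simeq\Fib(\widetilde B)_{h\pi}\arr\Fib(B).
\]
Choose a representative $\gamma\in G$ of each element of $\pi$. The loop space of the source is the disjoint union of the translates by the $\gamma$ of $\Omega\Fib(\widetilde B)=\Pt(G_0)$. By Lemma \ref{lem:sums}, the loop space of the target is $\Pt(G)=\coprod_\gamma\Pt(\gamma G_0)$. The map respects translation by $G$, so it carries each translate to the corresponding summand by an equivalence.
\end{proof}

\begin{remark}\label{rem:loop}
For $T=T^x$, the identification used in the first paragraph of the proof is the comparison map $\Pt(G_0)\to\Omega\Pt(\widetilde B)$ obtained by applying $\Pt$ to the square that defines $\Omega\widetilde B$. By naturality in $T$, this comparison map is $\Omega c$. The same comparison is defined for each $\Pt_k$, where it is an equivalence by Lemma \ref{lem:EM}, and it commutes with $\eta$ and $\can$.
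\end{remark}

\section{Symmetric monoidal Morita equivalences}\label{sec:morita}

In this section we prove Theorems \ref{thm:main} and \ref{thm:classification}. We identify $\Fib(B)$ with $\Lambda B$, so that there is a retraction $\rho\colon\Fib(B)\to B$. For connected $B$, looping it gives $\Omega\rho\colon\Pt(G)\to G$.

\begin{lemma}\label{lem:loopcompat}
For $k=\bQ$ or $\Fpb$, the maps $\eta\circ\Omega\rho$ and $\can$ from $\Pt(G)$ to $\Pt_k(G)$ are homotopic.
\end{lemma}

\begin{proof}
On the summand $\Pt(G_0)$ this follows from Remark \ref{rem:loop} by looping the homotopy \eqref{eq:compat} for $\widetilde B$. That homotopy is pointed because it is natural. Every other summand of $\Pt(G)$ is a translate of $\Pt(G_0)$ by some $\gamma\in G$, so it suffices to see that the maps commute with translation. For $\eta$ and $\can$ this is naturality. For $\Omega\rho$ it holds because translation by $\gamma$ is multiplication by $\eta(\gamma)$ in $\Omega\Fib(B)$, and $\Omega\rho$ is a loop map with $\Omega\rho\circ\eta\simeq\id$.
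\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Limits, colimits and tensor products in $\Mod_R^A$ are pointwise. So a tensor functor $E\colon\Mod_R^B\to\Mod_R^A$ is the same as a functor $g\colon A\to\Fib(B)$, with $g(a)=a^*E$. Theorem \ref{thm:fiber} gives all but the last assertion. Put $f=\rho g$.

The functor $E$ is the product, over the components $B_i$, of functors $\Mod_R^{B_i}\to\Mod_R^{f^{-1}B_i}$. A space is connected exactly when the unit of its category of parametrized modules is nonzero and indecomposable. Hence, if either $E$ or $f$ is an equivalence, then $f$ is bijective on components. We may therefore assume that $A$ and $B$ are connected.

Choose a basepoint $a\in A$ and an equivalence $a^*E\simeq x^*$. With $G'=\Omega A$, we obtain a map $\Omega g\colon G'\to\Pt(G)$, adjoint to a coalgebra map
\[
u\colon R[G']\arr R[G].
\]
We show that $E$ and $f$ are each equivalences exactly when $u$ is.

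The functor $E$ is conservative, since $x^*$ is. It has a left adjoint, which takes $a_!R$ to $x_!R$. The unit $a_!R\to Ex_!R$ is, at $a$, the $G'$-equivariant map $R[G']\to R[G]$ that preserves the identity element. Here $G'$ acts on $R[G]=x^*x_!R$ through $\Omega g$, so this map is $u$. Since $E$ preserves colimits and $a_!R$ generates $\Mod_R^A$, the unit is an equivalence on all objects if and only if $u$ is an equivalence. An adjunction with invertible unit and conservative right adjoint is an equivalence. So $E$ is an equivalence if and only if $u$ is.

On the other hand, Lemma \ref{lem:loopcompat} gives $u\otimes_Rk\simeq k[\Omega f]$ for $k=\bQ$ and every $k=\Fpb$. As $u$ is a map of connective modules, it is an equivalence if and only if $\Omega f$ is an integral homology equivalence. The components of a loop space are simple spaces. By Whitehead's theorem, this happens if and only if $\Omega f$, and hence $f$, is a weak equivalence.
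\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat a topological category $\cC$, regarded as an $\infty$-category. If $\pi_0\cC$ is a groupoid, then $\cC\simeq B\cC$, so (i) implies (ii). This is the known direction \cite{ABG,LM}. Base change to $\bZ$ shows that (ii) implies (iii).

Assume that $\Fun(\cC,\Mod_\bZ)\simeq\Mod_\bZ^B$ as in (iii). Evaluation at an object of $\cC$ is then a fiber functor on $\Mod_\bZ^B$. A morphism $c\to d$ gives a monoidal transformation between two such functors, which is invertible by Theorem \ref{thm:fiber}. Evaluating on the diagram $\bZ[\cC(e,-)]$ and taking $H_0$, we see that $\pi_0\cC(e,c)\to\pi_0\cC(e,d)$ is a bijection for every object $e$. So $\pi_0\cC$ is a groupoid, and $\cC\simeq B\cC$.

We now have a tensor equivalence $\Mod_\bZ^B\simeq\Mod_\bZ^{B\cC}$. By Theorem \ref{thm:classification} it determines a weak equivalence $B\cC\to B$. This proves (i). The last sentence of the theorem follows from Theorem \ref{thm:classification} in the same way.
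\end{proof}

We close with three examples that mark the limits of these results.

\begin{example}\label{ex:james}
The smash product cannot be omitted from Theorem \ref{thm:main}. Let $\alpha=\nu_4\eta_7\in\pi_8S^4$. Its suspension generates $\pi_9S^5\cong\bZ/2$, and it is stably trivial \cite{Toda}. Put $K=S^4\cup_\alpha e^9$ and $K'=S^4\vee S^9$, so that $\Sigma^\infty K\simeq\Sigma^\infty K'$. The James construction $JK$ is a connected monoid with classifying space $\Sigma K$, and $\Sigma^\infty_+JK$ is the free associative ring spectrum on $\Sigma^\infty K$. Thus $\Sigma^\infty_+JK\simeq\Sigma^\infty_+JK'$ as ring spectra, and $\Sp_{\Sigma K}$ is equivalent to the category of $\Sigma^\infty_+JK'$-modules. But $\pi_9\Sigma K=0$, while $\pi_9BJK'\cong\bZ/2$.
\end{example}

\begin{example}\label{ex:exotic}
The space $\Lambda B$ cannot be replaced by $B$ in Theorem \ref{thm:classification}, even for equivalences. For $B=K(\bZ,2)\times K(\bZ,3)$ we have $\Lambda B\simeq B\times K(\widehat\bZ,1)\times K(\widehat\bZ,2)$. The symmetric monoidal self-equivalences of $\Sp_B$ that lie over the identity of $B$ are therefore classified by $H^1(B;\widehat\bZ)\times H^2(B;\widehat\bZ)\cong\widehat\bZ$. Only the zero class is a pullback functor.
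\end{example}

\begin{example}
One side of the equivalence in Theorem \ref{thm:main} must be indexed by a space. Let $\cC$ have objects $0$ and $1$, with $\cC(0,1)$ an acyclic space that is not contractible, and with no other non-identity morphisms. Since $\Sigma^\infty_+\cC(0,1)\simeq\bS$, restriction along $\cC\to\{0<1\}$ is a symmetric monoidal equivalence on diagrams of spectra. The two categories are not equivalent.
\end{example}

\begin{remark}
Our arguments use the symmetric monoidal $\infty$-category, and we make no claim that the homotopy category with its smash product determines $B$. We also do not classify symmetric monoidal functors that preserve only colimits.
\end{remark}

\end{document}
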